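\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}\newcommand{\cW}{\mathcal W}
\newcommand{\bX}{\mathbf X}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Smooth rigidity for all Anosov diffeomorphisms of codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

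\begin{abstract}
We prove that a topological conjugacy between two $C^\infty$ Anosov diffeomorphisms of codimension one is $C^\infty$ if and only if the eigenvalues at corresponding periodic points agree. This holds in every dimension, with no assumption of closeness to a linear map, bunching, domination or genericity. In dimension at least three the stable and unstable Jacobians already suffice, except when both are cohomologous to constants. In that case they never do.
\end{abstract}
\maketitle

\section{Introduction}

An Anosov diffeomorphism $f\colon M\to M$ of a closed connected manifold preserves a splitting $TM=E^s\oplus E^u$ into a uniformly contracted and a uniformly expanded bundle. It has \emph{codimension one} if one of these is a line bundle. In this paper smooth means $C^\infty$, and all Anosov diffeomorphisms are smooth.

Let $h$ be a homeomorphism with $h\circ f=f'\circ h$. We say that $h$ \emph{matches eigenvalue data} if $Df^n(z)$ and $Df'^n(h(z))$ have the same characteristic polynomial whenever $f^n(z)=z$. We say that $h$ \emph{matches Jacobian data} if these two linear maps have the same stable Jacobian $J^s$ and the same unstable Jacobian $J^u$. Both conditions hold if $h$ is a $C^1$ diffeomorphism. The smooth rigidity problem asks when they force $h$ to be smooth.

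On surfaces they always do, by work of de la Llave, Marco and Moriy\'on~\cite{MM,dlL}. On $\T^4$ de la Llave~\cite{dlL} found counterexamples. Much is known when $f'$ is an irreducible toral automorphism. Local results were obtained in~\cite{GG,GKS,G2}, and global ones by DeWitt and Gogolev on $\T^3$~\cite{DG} and recently by Kalinin and Sadovskaya~\cite{KS} and Wang~\cite{W} in higher dimensions.

Far less is known when both maps are nonlinear. Near certain automorphisms with real spectrum, $C^{1+\mathrm{H\ddot older}}$ conjugacy was established in~\cite{GG,G1}. Gogolev and Rodriguez Hertz~\cite{GRH} introduced matching functions into this problem. They proved rigidity from Jacobian data on an open dense subset of a neighborhood of a codimension one automorphism which satisfies a bunching condition; see~\cite{GRH2} for flows. They singled out the case of constant Jacobians as the remaining difficulty. Marshall Reber and Pavez-Molina~\cite{MP} obtained $C^{1+\mathrm{H\ddot older}}$ rigidity in a full neighborhood of an automorphism of $\T^3$ with complex eigenvalues.

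\subsection{Results}
We solve the problem in codimension one.

\begin{theorem}\label{A}
Let $f$ and $f'$ be codimension one Anosov diffeomorphisms. Every topological conjugacy between them which matches eigenvalue data is a smooth diffeomorphism.
\end{theorem}

\begin{theorem}\label{B}
Let $f$ and $f'$ be codimension one Anosov diffeomorphisms in dimension at least three, and let $h$ be a topological conjugacy which matches Jacobian data. Then either $h$ is a smooth diffeomorphism, or both $\log J^sf$ and $\log J^uf$ are cohomologous to constants.
\end{theorem}

\begin{remarks}
\begin{enumerate}
\item The hypothesis on dimensions in Theorem~\ref{A} is sharp. De la Llave's skew product construction gives counterexamples whenever both $E^s$ and $E^u$ have dimension at least two.
\item The alternative in Theorem~\ref{B} is sharp. No diffeomorphism with constant Jacobians is determined by its Jacobian data (Remark~\ref{sharp}).
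\item In dimension three the codimension is always one. So Theorem~\ref{A} answers the problem posed in~\cite[Section 1.1]{GRH}, without its restriction to a neighborhood of an automorphism.
\item The proof of Theorem~\ref{A} uses jets of unbounded order, and we claim nothing in finite smoothness. We also do not treat irreducible diffeomorphisms of higher codimension.
\end{enumerate}
\end{remarks}

\subsection{Organization}
Section~2 reduces both theorems to smoothness of $h$ on the unstable leaf of one fixed point.

Section~3 proves Theorem~\ref{B}. As in~\cite{GRH}, we use the periodic cycle functionals of Katok and Kononenko~\cite{KK}. Without bunching they need not be $C^1$. We show that they are Sobolev functions and that their Taylor polynomials at homoclinic points are matching functions.

When both Jacobians are constant these functionals vanish. In Section~4 we extract from the traces a pair of functions whose \emph{derivatives} match along a dense set of vectors. Sections~5 and~6 show that, if $h$ is not smooth, such functions satisfy an overdetermined differential equation along an invariant foliation. Bernstein's inequality then forces them to be polynomials in the linear coordinates of the torus, and this leads to a contradiction.

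Several ideas are borrowed. Expansions of periodic data along homoclinic excursions are used in~\cite{GLRH}, and characters of homoclinic words in~\cite{CL}, following~\cite{P}. Lemma~\ref{normal} is a version of the normal forms of~\cite{GK}. Lemma~\ref{good} is in the spirit of the rigidity of Lipschitz foliations in~\cite{G3}.

\section{Preliminaries}

\subsection{Two smooth structures on a torus}
Since dimension two is known, let $d=\dim M\ge3$. Passing to inverses, assume $\dim E^s=1$. By the Franks--Newhouse theorem~\cite{F,N}, $f$ is conjugate to an automorphism $L$ of $\T^d$, and the conjugacy is bi-H\"older. We identify $M$ and $M'$ with $\T^d$ so that $f=f'=L$ and $h$ is the identity. The task is to show that two smooth structures on $\T^d$ coincide.

We may pass to iterates and put any periodic point at the origin $p$. Write
$$\R^d=U\times\R,\qquad L(x,y)=(Lx,\nu y),\qquad 0<\nu<1,$$
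where $U$ is the unstable subspace. As $\dim U\ge2$, the spectral radius $\lambda$ of $L$ satisfies $\lambda\nu<1$. We write $z+v$ and $z+t$ for the translates of $z$ by $v\in U$ and by $t\in\R$.

Every rational factor of the characteristic polynomial of $L$ has a root in the unit disc, so this polynomial is irreducible. Hence every nonzero invariant subspace is dense in $\T^d$. We will often use the following consequence.
\begin{itemize}
\item[(M)] A bounded, integer valued, semicontinuous function on $\T^d$ which is constant on stable lines is constant.
\end{itemize}

We identify $U$ with the unstable leaf of $p$, and put $U_y=U\times\{y\}$ and $T=L^{-1}|_U$. The symbols $U$ and $U'$ denote this leaf with the smooth structures from $M$ and $M'$. The word \emph{linear} refers to its vector space structure. The homoclinic points of $p$ form the dense subgroup
$$\Gamma=\{n_u:(n_u,n_s)\in\Z^d\}\subset U.$$
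We identify $\gamma\in\Gamma$ with the translation by $\gamma$. It is the stable holonomy $U\to U_{-n_s}$ followed by a deck transformation. Let $G$ be the group generated by $\Gamma$ and $T$.

A \emph{plaque} $B(z)$ is a ball of fixed small radius in an unstable leaf, for an adapted metric, and $B=B(p)$. Fix $\theta<1$ such that all derivatives of positive order of $f^{-m}$ on plaques are $O(\theta^m)$, and likewise for $f'$. Put $t_m=J^sf^m$ and $J_m=J^uf^m$.

We use the following standard facts.
\begin{enumerate}
\item The bundle $E^u$ is $C^1$~\cite{HPS}.
\item The potentials $\log J^sf$ and $-\log J^uf$ have zero pressure~\cite{B}.
\item A conjugacy which matches stable Jacobian data is uniformly smooth along the one-dimensional stable leaves (\cite{dlL}; see \cite[Section 3.1]{GRH}).
\item A map which is uniformly smooth along stable and along unstable leaves is smooth~\cite{J}.
\end{enumerate}

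Some periodic point has full Jacobian at most $1$. Otherwise the two potentials in (2) would share an equilibrium state, hence be cohomologous, and all periodic Jacobians would equal $1$. We take this point to be $p$, and let $\sigma=J^sf(p)=J^sf'(p)$. Since $\dim U\ge2$, there is $\rho_0$ with
\begin{equation}\label{gap}
\sigma<\rho_0<|\zeta|\quad\text{for all eigenvalues $\zeta$ of $DT(p)$, on $U$ and on $U'$.}
\end{equation}

\subsection{Polynomials}
By Sternberg's theorem~\cite{S}, $U$ has a global smooth chart centered at $p$ in which $T$ is in polynomial Poincar\'e--Dulac normal form. Let $\cP$ be the ring of polynomials in this chart. It is a sum of finite dimensional generalized eigenspaces of $F\mapsto F\circ T$. Let $\cP_\rho$ be the sum of those with eigenvalues of modulus greater than $\rho$. We always choose $\rho$, including $\rho_0$, different from these moduli.

Let $\Pi_\rho F\in\cP_\rho$ be the corresponding part of the Taylor series of $F$ at $p$. For large $k$, Taylor's formula gives
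\begin{equation}\label{taylor}
\|(F-\Pi_\rho F)\circ T^m\|_{C^k(B)}\le C\rho^m\|F\|_{C^k(B)}.
\end{equation}
In particular, every finite dimensional $T$-invariant space of smooth functions lies in $\cP$. We will repeatedly use that an exponential polynomial in $m$ whose bases have modulus greater than $\rho$ vanishes identically if it is $O(\rho^m)$.

\subsection{From one leaf to the manifold}

\begin{lemma}\label{leaf}
If $h$ matches Jacobian data and $h\colon U\to U'$ is a diffeomorphism, then $h$ is a smooth diffeomorphism.
\end{lemma}

\begin{proof}
Let $a_n$ be the supremum of $|D^kh|$ on $f^n(B)$, computed in uniform leafwise charts. Differentiate $h=f'^m\circ h\circ f^{-m}$ $k$ times. The term containing $D^kh$ has coefficient at most $C_k(C\theta^k)^m$. Fix $k$ and then $m\ge2$ so large that this is below $1/4$.

The other terms are bounded multiples of products of lower derivatives of $h$, of total order at most $k$. For small $r$, the $r$-neighborhood of $f^n(B)$ lies in $f^{n+1}(B)$. Let $\omega(r)$ be the modulus of continuity of $h$. Interpolation on $r$-balls gives
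$$|D^jh|\le C\omega(r)^{1-j/k}(a_{n+1}+r^{-k})^{j/k}\quad\text{on }f^n(B).$$
So each product is at most $C\omega(r)a_{n+1}+C_r(1+a_{n+1})^{1-1/k}$. For small $r$ we obtain $a_{n+m}\le\frac12a_{n+1}+C$, and $a_n$ is bounded.

Since $U$ is dense, $h$ is uniformly smooth along all unstable leaves. Apply facts (3) and (4), and repeat the argument for $h^{-1}$.
\end{proof}

\section{Proof of Theorem~\ref{B}}

\subsection{Taylor polynomials at homoclinic points}
Call a continuous function $F$ on an open subset of $U$ \emph{tame} if it has smooth approximations $F_m$ with the following properties, locally uniformly in $x$ and for all large $m$. First, $|F(x)-F_m(x)|\le Ct_m(x)$. Second, for each $k$ the functions $F_m\circ f^{-m}$ are bounded in $C^k(B(f^mx))$. Smooth functions are tame, with $F_m=F$.

\begin{lemma}\label{tame}
For each $\gamma\in\Gamma$ there is an isomorphism $D_\gamma\colon T_pU\to T_\gamma U$ with the following property. If $F$ is tame near $\gamma$, there is $P\in\cP_{\rho_0}$ such that
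\begin{equation}\label{part}
F\circ\gamma\circ T^m=P\circ T^m+O(\rho_0^m)\ \text{ on }B,\qquad \lim_m dF_m(\gamma)\circ D_\gamma=dP(p).
\end{equation}
\end{lemma}

\begin{proof}
Let $\gamma=n_u$ and $y_m=-\nu^mn_s$. Then $\gamma T^m$ is the stable holonomy $U\to U_{y_m}$ followed by the smooth map $Q_m(z)=L^{-m}z+n$. Let $H_m\colon B\to U_{y_m}$ be the projection along a fixed smooth transverse foliation which has $W^s_{loc}(p)$ as a leaf. It differs from the stable holonomy by $O(\sigma^m)$.

The functions $G_m=F_m\circ Q_m\circ H_m$ are bounded in every $C^k(B)$, and $G_m=F\circ\gamma\circ T^m+O(\sigma^m)$. Take $\sigma<\sigma_1<\rho_0$. By interpolation, $G_{m+1}=G_m\circ T+O(\sigma_1^m)$ in every $C^k(B)$. So $(\Pi_{\rho_0}G_m)\circ T^{-m}$ converges to some $P\in\cP_{\rho_0}$. By \eqref{taylor}, $G_m=P\circ T^m+O(\rho_0^m)$ in $C^k(B)$. This gives the first claim.

By \eqref{gap} we also have $dG_m(p)\,DT^{-m}(p)\to dP(p)$. Taking coordinate functions for $F$ shows that $D(Q_mH_m)(p)\,DT^{-m}(p)$ has a limit $D_\gamma$. Its determinant is nonzero by bounded distortion of $J^u$ along the stable line of $p$. The second claim follows.
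\end{proof}

\begin{lemma}\label{sheaf}
Let $\cA$ be a $T$-invariant sheaf of vector spaces of smooth functions on $U$. Suppose that the polynomial $P$ in \eqref{part} belongs to $\cA$ whenever $F$ does. Then $\cK(x)=\bigcap_{F\in\cA}\ker dF(x)$ has constant dimension and is cut out by $\cA\cap\cP_{\rho_0}$. It is tangent to a smooth $T$-invariant foliation, and $D_\gamma\cK(p)=\cK(\gamma)$.
\end{lemma}

\begin{proof}
Let $r$ be the rank of the differentials of $\cA$ at $p$. By \eqref{part} with $\gamma=0$, the space $\cA\cap\cP_{\rho_0}$ has rank $r$ at $p$. So it has rank at least $r$ near $p$, and then everywhere by invariance. By \eqref{part}, the rank of $\cA$ is at most $r$ on the dense set $\Gamma$. By semicontinuity it is at most $r$ everywhere. All claims follow.
\end{proof}

\subsection{Matching functions}
A \emph{matching function} is a function on an open subset of $U$ which is smooth for both structures. If $F$ is tame for both structures, Lemma~\ref{tame} gives polynomials $P$ on $U$ and $P'$ on $U'$ with $(P-P')(T^mx)=O(\rho_0^m)$. Hence $P=P'$ is a matching function. So Lemma~\ref{sheaf} applies to the sheaf of matching functions. We denote the resulting foliation by $\cK$.

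If $\cK=0$, then $h^{-1}\colon U'\to U$ is smooth. By Sard's theorem it is a local diffeomorphism somewhere, so the analogous foliation of $U'$ is trivial too. Thus
\begin{equation}\label{K0}
\cK=0\ \Longrightarrow\ h\colon U\to U'\text{ is a diffeomorphism.}
\end{equation}

\begin{lemma}\label{sobolev}
A function $F$ on $U$ which is tame for both structures is constant on the leaves of $\cK$.
\end{lemma}

\begin{proof}
Since $P$ is a matching function, Lemmas~\ref{tame} and~\ref{sheaf} show that $\lim_j dF_j(\gamma)$ vanishes on $\cK(\gamma)$ for each $\gamma\in\Gamma$.

Fix a small $\eps>0$. By interpolation, $(F_{m+1}-F_m)\circ f^{-m}$ has $C^1$ norm $O(t_m^{1-\eps})$ on plaques. Since $\dim U\ge2$, we have $\|Df^m|_{E^u}\|\le C\theta^mJ_m$. Therefore
$$|dF_{m+1}-dF_m|\le Cb_m,\qquad b_m=\theta^m\,t_m^{1-\eps}J_m .$$
An unstable Bowen ball of length $m$ has volume comparable to $J_m^{-1}$. The sum of $t_m$ over a separated set of their centers is bounded, because $\log J^sf$ has zero pressure. So for small $\eps$ the integral of $b_m$ over a compact set decays exponentially. Hence $F\in W^{1,1}_{loc}$, and $dF(x)=\lim_j dF_j(x)$ at almost every $x$, with $\sum_j b_j(x)<\infty$.

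Fix such an $x$. Choose $\gamma_m\in\Gamma$ such that $f^m\gamma_m$ lies in $B(f^mx)$ and on a fixed compact piece of the stable line of $p$. For $j\le m$ we have $b_j(\gamma_m)\le Cb_j(x)$. For $j\ge m$ the numbers $b_j(\gamma_m)$ decay geometrically from $b_m(\gamma_m)$, because $\sigma J^uf(p)\le1$. It follows that $\lim_jdF_j(\gamma_m)\to dF(x)$.

So $dF$ vanishes on $\cK$ almost everywhere. As $\cK$ is smooth and $F$ is a continuous Sobolev function, $F$ is constant on its leaves.
\end{proof}

\subsection{Periodic cycle functionals}
Let $\phi$ be $\log J^uf$ or $\log Jf-\log J^uf$; the latter is cohomologous to $\log J^sf$. Then $\phi$ is $C^1$ on $M$ and uniformly smooth along unstable leaves. The functional of a quadrilateral is
$$\Delta(z;v,t)=\sum_{j\in\Z}\big[\phi(L^j(z+v+t))-\phi(L^j(z+v))-\phi(L^j(z+t))+\phi(L^jz)\big].$$
By the Livshits theorem, the corresponding potential of $f'$ gives the same $\Delta$.

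For fixed $t$, the function $F(x)=\Delta(p;x,t)$ is tame. To see this, fix a smooth line field transverse to $E^u$. Define $\hat x\in U_t$ by requiring that $f^m\hat x$ be the point where the integral curve through $f^mx$ meets $B(f^m(x+t))$. In the series for $F$, discard the differences $\phi(f^j(x+t))-\phi(f^jx)$ with $j\ge m$, and replace $x+t$ by $\hat x$ in the others. Call the result $F_m$.

The discarded terms total $O(t_m)$. The $j$-th remaining term changes by $O(\theta^{m-j}t_m)$. After composition with $f^{-m}$, its derivatives are $O(\theta^{m-j})$. This proves tameness, and the same argument applies in $M'$.

Suppose that $h$ is not a smooth diffeomorphism. By Lemma~\ref{leaf} and \eqref{K0}, the leaf $K$ of $\cK$ through $p$ is not a point. By Lemma~\ref{sobolev}, $\Delta(p;v,t)=0$ for all $v\in K$ and all $t$. Since $\Delta$ is additive along the stable line of $p$, which is dense, $\Delta(z;v,t)=0$ for all $z$.

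Take the Fourier coefficient at $k\in\Z^d\setminus\{0\}$ in the linear coordinates:
$$(e^{2\pi ik\cdot v}-1)(e^{2\pi ik\cdot t}-1)\sum_{j\in\Z}\widehat{\phi\circ L^j}(k)=0 .$$
The set $K$ is connected, contains $0$ and spans a nonzero invariant subspace. So $v$ and $t$ can be chosen to make the first two factors nonzero. Thus $\sum_j\int(\phi\circ L^j)\psi=0$ for all trigonometric polynomials $\psi$ of mean zero. By exponential decay of correlations for H\"older functions, this extends to $\psi=\phi-\int\phi$.

So $\phi$ has zero asymptotic variance for Haar measure, and is therefore cohomologous to a constant~\cite[Proposition 4.12]{PP}. This holds for both choices of $\phi$, and Theorem~\ref{B} is proved.\qed

\section{Constant Jacobians}

From now on the stable and unstable Jacobians of $f$ and $f'$ are cohomologous to constants. By Theorem~\ref{B}, this is the only remaining case of Theorem~\ref{A}.

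\subsection{The stable flow}
By fact (2), the constants are those of $L$. By facts (3) and (4), the linear coordinate $y$ is a smooth submersion for both structures. In particular the unstable foliation is smooth. Moreover,
\begin{equation}\label{bunch}
\nu^m\|Df^m|_{E^u}\|\le C\nu^m\theta^mJ_m\le C\theta^m .
\end{equation}
By the section theorem~\cite{HPS}, $E^s$ is $C^{1+\alpha}$ for some $\alpha>0$. So the flow $z\mapsto z+t$ is $C^{1+\alpha}$, the group $G$ acts on $U$ by $C^{1+\alpha}$ diffeomorphisms, and $D_\gamma=D\gamma(p)$. For smooth $F$ the first estimate in \eqref{part} now holds in $C^1(B)$, since $H_m$ and the stable holonomy are $O(\nu^m)$-close in $C^1$.

The derivative of the stable flow on $E^u$ is called the \emph{linear holonomy}. It is uniformly smooth in $t$ on compact intervals. Indeed, trivialize $E^u$ along stable lines by a smooth connection. The linear holonomy is then $\lim_m Df^m(z+t)^{-1}Df^m(z)$. By \eqref{bunch}, successive terms differ by a right factor $I+O(\theta^m)$ in every $C^k$ norm in $t$.

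\begin{remark}\label{sharp}
Such an $f$ preserves a smooth volume, by the smooth Livshits theorem~\cite{LMM}. Compose $f$ with a small diffeomorphism, supported near $p$, which fixes $p$ and preserves both $y$ and the volume. The result has the same constant Jacobians. Since $\dim U\ge2$, we can change the trace of $Df(p)$ in this way. The conjugacy given by structural stability then matches Jacobian data but is not a $C^1$ diffeomorphism.
\end{remark}

\subsection{The linear part of the smooth structure}
Call a function on $U$ \emph{good} if all its linear translates lie in one space $\cP_\rho$. Good functions form an algebra invariant under $T$ and under translations.

A finite dimensional translation invariant space of continuous functions consists of exponential polynomials. If it is also $T$-invariant, its finite set of frequencies is invariant under a contraction, so it consists of polynomials in the linear coordinates. Hence good functions are such polynomials, and their linear directional derivatives $\partial_v$ are good.

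\begin{lemma}\label{LY}
Let $Y\in\cP_\rho$ and $z\in U$. If $|Y(z+x)|\le A(1+|x|)^\beta$ for all $x\in U$, then $\|Y\|_{C^k(B(z))}\le C(k,\beta,\rho)A$.
\end{lemma}

\begin{proof}
For each $k$, the chain rule and interpolation give an $m$ such that
$$\|Y\|_{C^k(B(z))}\le\theta^{km/2}\|Y\circ f^m\|_{C^k(B(T^mz))}+C\|Y\circ f^m\|_{C^0(B(T^mz))}.$$
Iterate this. After $j$ steps the $C^0$ norm is at most $CA\lambda^{\beta jm}$. Since $T^{jm}z\to p$, the $C^k$ norm is $O(\rho^{-jm})$. For large $k$ the first term tends to zero and the others sum to at most $CA$.
\end{proof}

\begin{lemma}\label{good}
Let $W\subset U$ be a nonzero $L$-invariant subspace and let $X\in\cP$. Suppose that on each coset of $W$ the function $X$ is a polynomial of bounded degree in the linear coordinates. Then $X$ is good.
\end{lemma}

\begin{proof}
Suppose not. Let $j\ge0$ be the largest integer such that $\partial_v^jX$ is not good for some $v\in W$, and fix such a $v$. Since $X\in\cP$, it grows at most like $(1+|x|)^\beta$ for some $\beta$. So do its derivatives along $W$, which are finite linear combinations of translates.

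Fix $x_0\in U$. As $W$ is dense in $\T^d$, there are $w_R=Rv+o(R)\in W$ such that $z_R=x_0+w_R$ tends to $p$ in $\T^d$ as $R\to\infty$. Put
$$Y_R=R^{-j}\Big[X-\sum_{i>j}\tfrac1{i!}(\partial_{w_R}^iX)(\,\cdot-w_R)\Big].$$
By maximality of $j$, all $Y_R$ lie in one space $\cP_\rho$. By Taylor's formula along $W$,
$$Y_R(z_R+x)=R^{-j}\sum_{i\le j}\tfrac1{i!}\partial_{w_R}^iX(x_0+x)\longrightarrow Z(x):=\tfrac1{j!}\partial_v^jX(x_0+x),$$
and these functions are bounded by $A(1+|x|)^\beta$ uniformly in $R$.

Apply Lemma~\ref{LY} to $Y_R\circ f^m$ at $T^mz_R$, and let $R\to\infty$. We find that $Z\circ f^m$ is smooth on $B$, with $C^k$ norm $O(\lambda^{\beta m})$. Apply \eqref{taylor} to $Z=(Z\circ f^m)\circ T^m$, and likewise to each $Z\circ f^i$. This gives $Z\in\cP_{\rho_1}$ for any $\rho_1<\lambda^{-\beta}$. Since $\rho_1$ does not depend on $x_0$, the function $\partial_v^jX$ is good, a contradiction.
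\end{proof}

Let $V\subset U$ be the common kernel of the linear functionals which are smooth on $U$. These functionals are good, and $V$ is $L$-invariant.

By Lemma~\ref{LY}, they are uniformly smooth along unstable leaves. Extended to $\R^d$ as constants along stable lines, they are smooth by fact (4). The rank of their differentials is constant by (M), and is full by Sard's theorem. Thus the cosets of $V$ form a smooth foliation of $M$. On $U$ they are the fibers of a polynomial submersion. Also, $V=0$ exactly when the smooth structure of $U$ is the linear one.

\emph{Good functions are constant along $V$.} Otherwise repeated differentiation would give a good function $\ell+b$, where $\ell$ is linear and nonzero on $V$, and $b$ is a polynomial in the smooth linear functionals. Then $\ell$ would be smooth.

\begin{lemma}\label{alongV}
The following functions are locally constant along $V$.
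\begin{enumerate}
\item[(a)] Matching functions, if $h\colon U\to U'$ is not a diffeomorphism.
\item[(b)] Given $0\ne e\in T_pU$, smooth functions $F$ on open subsets of $U$ such that $dF(Dw\,e)=0$ whenever $w\in G$ and $wp$ is in the domain.
\end{enumerate}
\end{lemma}

\begin{proof}
Both sheaves satisfy the hypothesis of Lemma~\ref{sheaf}. For (b) this follows from the $C^1$ form of \eqref{part}. In both cases the resulting foliation is nontrivial; for (a) this is \eqref{K0}.

The tangent distribution of this foliation is $\Gamma$-invariant at the points of $\Gamma$, hence everywhere by continuity. Let $K$ be the leaf through $p$, and let $P\in\cP_{\rho_0}$ belong to the sheaf. Then $P$ is constant on $\gamma+K$ for all $\gamma\in\Gamma$, and so on all translates of $K$. The closed subgroup generated by $K$ is a nonzero invariant subspace, and $P$ is constant on its cosets. By Lemma~\ref{good}, $P$ is good, hence constant along $V$. Such polynomials cut out the foliation.
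\end{proof}

\subsection{Matching pairs}
Fix $e\in T_pU$ and $e'\in T_pU'$. Write $D'$ for derivatives on $U'$. A \emph{matching pair} is $\bX=(X,X')\in C^\infty(U)\times C^\infty(U')$ such that
\begin{equation}\label{pair}
dX(Dw\,e)=dX'(D'w\,e')\qquad\text{for all }w\in G.
\end{equation}
Matching pairs form a vector space invariant under $T^{\pm1}$. The next statement concerns any two structures with constant Jacobians, and makes no assumption on eigenvalues.

\begin{proposition}\label{main}
Suppose that $h\colon U\to U'$ is not a diffeomorphism and that $e\neq0$. If $(X,X')$ is a matching pair and $X\in\cP$, then $X$ is constant along $V$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{A}, assuming Proposition~\ref{main}]
By Lemma~\ref{leaf} we may suppose that $h\colon U\to U'$ is not a diffeomorphism. Then $V$ and the corresponding subspace $V'$ for $M'$ are not both zero. Let $\Lambda$ and $\Lambda'$ be the derivatives of $T$ at $p$ along $V$ and $V'$. Let $\kappa$ be the largest modulus of an eigenvalue of either; by symmetry, assume it is attained by $\Lambda$. Let $E$ and $E'$ be the sums of the generalized eigenspaces of modulus $\kappa$.

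Consider the leafwise differentials $d_VX$ of polynomials. Those which vanish at $p$ decay under $T^m$ at an exponential rate smaller than $\kappa$. So evaluation at $p$ identifies their generalized eigenspaces of modulus $\kappa$ with $E^*$. Thus each $\xi\in E^*$ extends to a form $d_VX_\xi$ with $X_\xi\in\cP$. Define $\Xi(x)\colon T_x(x+V)\to E$ by $\xi\circ\Xi=d_VX_\xi$. By \eqref{taylor}, in coordinates near $p$,
\begin{equation}\label{top}
DT^m(x)|_V=\Lambda^m\,\Xi(x)+O(\kappa_1^m),\qquad\kappa_1<\kappa,
\end{equation}
locally uniformly in $x$. Put $c(\gamma)=\Xi(\gamma)\,D\gamma(p)|_E$, and define $c'(\gamma)$ on $E'$ in the same way.

Each $w=\gamma T^N$ with $N>0$ has a fixed point in $U$. A stable holonomy conjugates $Dw$ at this point to $Df^{-N}|_{E^u}$ at a periodic point. So $Dw$ and $D'w$ have equal traces. On $U/V$ and on $U/V'$ the action is linear. Writing $L^{-N}$ for the linear map, we obtain
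\begin{equation}\label{trace}
\tr Dw|_V+\tr L^{-N}|_{V'}=\tr D'w|_{V'}+\tr L^{-N}|_V .
\end{equation}

Take $w=\gamma_1T^{m+l_1}\cdots\gamma_jT^{m+l_j}$ and let $m\to\infty$. Along the orbit of the fixed point, each $\gamma_i$ is applied exponentially close to $p$. By \eqref{top} and H\"older continuity of $D\gamma_i$,
$$\tr Dw|_V=\tr\big(c(\gamma_1)\Lambda^{m+l_1}\cdots c(\gamma_j)\Lambda^{m+l_j}\big)+O(\kappa_2^m),\qquad\kappa_2<\kappa^j.$$
So the parts of modulus $\kappa^j$ of the two sides of \eqref{trace} agree as exponential polynomials in $m$. Set $m=0$.

Let $V_\kappa\subset V$ and $V'_\kappa\subset V'$ be the parts of modulus $\kappa$ for the linear map $L^{-1}$. The free monoid on the letters $\gamma\in\Gamma$ and $T$ acts on $E$ by $c(\gamma)$ and $\Lambda$, and similarly on $E'$. It acts on $V_\kappa$ and $V'_\kappa$ by the identity and $L^{-1}$. We have shown that $E\oplus V'_\kappa$ and $E'\oplus V_\kappa$ have the same character. By the Brauer--Nesbitt theorem they have the same composition factors.

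Choose a composition factor of $E$, and a matrix coefficient of it with value $1$ on the empty word. It is given by some $e\in E$ and $\xi\in E^*$ with $\xi(e)=1$. For all $l\in\Z$,
$$\xi\big(c(\gamma)\Lambda^le\big)=dX_\xi\big(D(\gamma T^l)\,e\big).$$
If the factor occurs in $E'$, we get $e'$ and $X'$ such that $(X_\xi,X')$ is a matching pair. If it occurs in $V_\kappa$, we get a matching pair with $U'$ replaced by the linear structure, which differs from $U$ because $V\ne0$. In both cases Proposition~\ref{main} contradicts $dX_\xi(e)=1$.
\end{proof}

\section{Envelopes along stable lines}

Matching pairs are defined on the single leaf $U$. In this section we extend the spaces of their jets to bundles over $\T^d$.

Let $\cJ$ be the bundle of $k$-jets of functions along unstable leaves in $M$ or $M'$, or along $V$ in $M$, or a direct sum of these. The map $L$ acts on $\cJ$ by a bundle automorphism $A$. We write $z+t$ for the points of the stable line of $z$.

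\subsection{Polynomial sections}

\begin{lemma}\label{normal}
There are constants $D_0,C_0$ and a continuous family of trivializations $\Psi_z(t)\colon\cJ_z\to\cJ_{z+t}$, uniformly smooth on compact $t$-intervals, with the following properties.
\begin{enumerate}
\item[(a)] For $m\ge0$, the matrices $\Psi_{L^mz}(\nu^mt)^{-1}A^m\Psi_z(t)$ and their inverses are polynomials in $t$ of degree at most $D_0$. They are $O(C_0^m)$ on compact intervals.
\item[(b)] The transitions from $\Psi_z$ to $\Psi_{z+s}$, and the natural projections between jet bundles, are polynomials of degree at most $D_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Split $\cJ$ smoothly into its graded pieces, which are symmetric powers of cotangent bundles. Trivialize each piece by linear holonomy. Then $A$ becomes a block triangular matrix $A_z(t)$ whose diagonal blocks do not depend on $t$.

Let $\bar A_z(t)$ be its Taylor polynomial of degree $D$. Because of the triangular form, the cocycle products $\bar A_z^m(t)$ and their inverses have degree bounded independently of $m$. They are $O(C_0^m)$, with $C_0$ independent of $D$.

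Successive terms of the sequence $A_z^m(t)^{-1}\bar A_z^m(t)$ differ by a right factor $I+O(C_0^{2m}\nu^{mD})$ in every $C^k$ norm. For large $D$ the sequence therefore converges, and the limit conjugates $A$ to $\bar A$. This gives $\Psi$ and (a).

Each map in (b) commutes with the dynamics and is uniformly smooth in $t$. So it equals a map of the same kind, evaluated at $\nu^mt$ and multiplied on both sides by matrices as in (a). Replace the middle factor by its Taylor polynomial of a fixed large degree, and let $m\to\infty$. The map is a limit of polynomials of bounded degree.
\end{proof}

We can thus speak of \emph{polynomial sections} of $\cJ$ and of $\cJ^*$ over a stable line. A \emph{family} assigns to each stable line a space of polynomial sections of bounded degree, depending continuously on a point of the line.

Let $\cS_D$ be the span, over all base points $z$ on a line, of the sections which have degree at most $D$ in $\Psi_z$. Its dimension is bounded and lower semicontinuous. By (M) it is constant, so $\cS_D$ is a family.

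\begin{lemma}\label{rank}
Given a family in $\cJ^*$ and a family in $\cJ$, the rank of their pairing at a point $z$ is independent of $z$.
\end{lemma}

\begin{proof}
The generic rank $r$ along a line is constant by (M). Let $I(z)\subset\R[t]$ be the span of the $r\times r$ minors of the pairing at $z+t$. By (M) again its dimension is constant, so $I(z)$ depends continuously on $z$.

The space $I(z+s)$ is the shift of $I(z)$ by $s$. In Pl\"ucker coordinates this is a polynomial curve in $s$, so it has a shift invariant limit as $s\to\infty$. Since $z$ is recurrent, $I(z)$ equals this limit. A nonzero shift invariant space of polynomials contains $1$, so the minors have no common zero.
\end{proof}

\subsection{The envelope}
We call the jets of matching pairs at points of $U\subset\T^d$ the \emph{data}. If $\cJ$ consists of jets in $M$ only, we use first components. A \emph{relation} is a section of $\cJ^*$ over a stable interval which annihilates all data over that interval.

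Nearby stable lines cross the same plaques of $U$. So the dimension of the space $R_D$ of relations in $\cS_D$ is upper semicontinuous, and by (M) $R_D$ is a family. By Lemma~\ref{rank} its values form a subbundle of $\cJ^*$, which is independent of $D$ for large $D$.

The annihilator of this subbundle is the \emph{envelope} $\cE(\cJ)$. It is a continuous invariant subbundle of $\cJ$, uniformly smooth along stable lines, and it contains the data.

\begin{lemma}\label{env}
\begin{enumerate}
\item[(a)] A natural projection $\cJ\to\bar\cJ$ maps $\cE(\cJ)$ onto $\cE(\bar\cJ)$.
\item[(b)] Every smooth relation annihilates $\cE(\cJ)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We must show that $\cE(\cJ)^\perp\cap\bar\cJ^*=\cE(\bar\cJ)^\perp$. The right side is contained in the left. Equality holds at generic points of each line, by linear algebra over $\R(t)$ and clearing denominators.

For large $D$, the sections in $\cS_D$ with values in the kernel of the projection form a family by (M). They span this kernel everywhere by Lemma~\ref{rank}. Pair them with $R_D$. By Lemma~\ref{rank}, the left side has constant dimension, so equality holds everywhere.

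(b) Fix $D$. By compactness there are $t_0$ and $C$ with the following property. For every $z$, the distance from a section in $\cS_D$ to $R_D$ is at most $C$ times its largest value on finitely many bounded data, located at points $z+t$ with $|t|\le t_0$.

Let $r$ be a smooth relation near $z$, and pull it back by $A^m$ to the line of $L^{-m}z$. By Taylor's formula and Lemma~\ref{normal}, on $|t|\le t_0$ the pullback is within $O(C_0^m\nu^{m(D-D_0)})$ of a section in $\cS_D$. So it is equally close to $R_D$. Evaluate at $t=0$ and push forward again. The distance from $r(z)$ to $\cE(\cJ)^\perp$ is $O(C_0^{2m}\nu^{m(D-D_0)})$, which tends to zero if $D$ is large.
\end{proof}

\section{Proof of Proposition~\ref{main}}

We may assume $V\ne0$. Let $\mathcal X$ be the space of matching pairs with both components polynomial.

\subsection{Polynomial matching pairs have finite type along $V$}

\begin{lemma}\label{finite}
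There is $r$ such that, for every $k$, the $k$-jets along $V$ at $p$ of the first components of $\mathcal X$ span a space of dimension at most $r$.
\end{lemma}

\begin{proof}
\emph{An algebraic correspondence.} For a nonempty open set $O\subset U$, consider the Zariski closure of $\{(x,x):x\in O\}$ in $U\times U'$, using the polynomial charts. Choose $O$ for which this closure $\cN$ is minimal. Then every open piece of the diagonal over $O$ is Zariski dense in $\cN$, and $\cN$ is irreducible. The projections $\pi\colon\cN\to U$ and $\pi'\colon\cN\to U'$ are dominant.

Consider the polynomial one-forms on $U\times U'$ which vanish on $(Dw\,e,D'w\,e')$ whenever $wp\in O$. Let $(a_i,a_i')$ be a basis of their annihilator over the field of rational functions on $\cN$. By \eqref{pair},
\begin{equation}\label{onN}
dX(a_i)=dX'(a_i')\quad\text{on }\cN,\qquad\text{for all }(X,X')\in\mathcal X .
\end{equation}
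Outside a proper subvariety, $Dw\,e$ lies in the span of the vectors $a_i(wp,wp)$.

Choose a point of the diagonal outside this subvariety at which the following Zariski open conditions hold. The variety $\cN$ is nonsingular, the $(a_i,a_i')$ are regular, and $\pi,\pi'$ are submersions. The vector fields tangent to the fibers of $\pi$ or of $\pi'$ generate a Lie algebra of constant rank. We work in a small box around this point, with analytic coordinates $(x,s)$ such that $\pi(x,s)=x$. Let $\mathbb F$ be the field of quotients of analytic functions on the box.

\emph{The jets of $X'$ determine those of $d_VX$.} Consider linear maps $\mathcal X\to\mathbb F$. Let $\cM'_k$ be the $\mathbb F$-span of the derivatives of $X'$ of order at most $k$. Let $\cM_k$ be the $\mathbb F$-span of the derivatives of $d_VX$ of order at most $k$. Their unions $\cM'$ and $\cM$ are closed under differentiation along analytic vector fields. We claim that $\cM\subset\cM'$.

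Let $\mathfrak g$ be the set of meromorphic vector fields $b(x)$ such that the map $\bX\mapsto bX$ is in $\cM'$. It is a Lie algebra and a vector space over meromorphic functions of $x$. Differentiating \eqref{onN} in $s$ shows that $\bX\mapsto dX(b)$ is in $\cM'$ for all $b$ in the $\mathbb F$-span of the $s$-derivatives of the $a_i$. This span is invariant under $\partial_s$, so its reduced echelon basis is independent of $s$. That basis therefore lies in $\mathfrak g$.

On an open set, $\mathfrak g$ thus defines a foliation whose tangent spaces contain all vectors $Dw\,e$ based there. By Lemma~\ref{alongV}(b), its first integrals are constant along $V$. So $\mathfrak g$ contains the analytic vector fields tangent to $V$. This proves the claim.

\emph{Propagation along the fibers.} A vector field tangent to the fibers of $\pi$ preserves each $\cM_k$. A vector field tangent to the fibers of $\pi'$ preserves each of the finite dimensional spaces $\cM\cap\cM'_k$, which exhaust $\cM$. So for a field $\eta$ of either kind and each $k$ there is $k_1$ with
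$$\eta^j\cM_k\subset\cM_{k_1}\qquad\text{for all }j\ge0 .$$
These inclusions involve countably many coefficients in $\mathbb F$, and at almost every point $z$ all of them are regular. At such a point, if $d_VX$ vanishes to order $k_1$, then by analyticity it vanishes to order $k$ along the $\eta$-orbit of $z$.

Fix frames for the two fibrations. Compose their flows, running through the frames $\dim\cN$ times. By Krener's form of Chow's theorem~\cite{Kr}, the points so reached from $z$ contain an open subset of the leaf through $z$ of the generated Lie algebra. For almost every $z$ and almost all times, every intermediate point is regular in the above sense. So there is $k_2$ such that, for almost every $z$, if $d_VX$ vanishes to order $k_2$ at $\pi(z)$, then it vanishes on the projection of this local leaf.

The first integrals of the Lie algebra are functions both of $x$ alone and of $x'$ alone. Restricting to the diagonal shows that they are matching functions. By Lemma~\ref{alongV}(a), the projection of the leaf contains a neighborhood of $\pi(z)$ in its coset of $V$.

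Hence, for $x$ in a set of positive measure, the jets along $V$ at $x$ span a space of dimension at most some $r$, independent of their order. This says that certain analytic minors vanish. So it holds at every $x\in U$, and in particular at $p$.
\end{proof}

\subsection{The envelope has finite type along $V$}
Let $\cJ_k$ be the direct sum of the bundles of unstable $k$-jets in $M$ and in $M'$.

\begin{lemma}\label{realize}
Every element of $\cE(\cJ_k)$ at $p$ is the $k$-jet of a pair in $\mathcal X$.
\end{lemma}

\begin{proof}
Choose $\rho$ so small that $\Pi_\rho$ preserves $k$-jets at $p$. Choose $l\ge k$ with $\theta^{l/2}<\rho$ and $\nu^{l/2}<\rho$, and put $D=l+D_0$, where $D_0$ is the constant for $\cJ_l$.

By Lemma~\ref{env}(a), the given element lifts to $\cE(\cJ_l)$. Represent the lift by a pair $\bX_0$ of smooth functions on $U$. Its jet is annihilated by $R_D$. By linear algebra, there are finitely many deck translates $\bX_i$ of matching pairs, defined on leaves $U_{y_i}$, such that
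\begin{equation}\label{moments}
\langle r(0),j^l\bX_0\rangle=\sum_{i\ge1}\langle r(y_i),j^l\bX_i\rangle\qquad\text{for all }r\in\cS_D .
\end{equation}
Here $\cS_D$ consists of sections of $\cJ_l^*$ over the stable line of $p$.

For $w\in G$, move $Dw\,e$ and $D'w\,e'$ to the point $(wp,y)$ by linear holonomy. For a pair $\bX$ on $U_y$, let $S_w(y)\bX$ be the difference of the values of $dX$ and $dX'$ on these vectors. By \eqref{pair}, $S_w(y_i)\bX_i=0$ for all $w$ and all $i\ge1$.

Fix $w$ and write $m=m_1+m_2$ with $m_1=\lfloor m/2\rfloor$. Then
$$S_{T^mw}(y)\bX=S_{T^{m_1}w}(\nu^{m_2}y)\,(\bX\circ f^{-m_2}).$$
The functional $S_{T^{m_1}w}(t)$ is based at distance $O(\theta^{m_1})$ from $(0,t)$ and is uniformly smooth in $t$. The pairs $\bX\circ f^{-m_2}$ have bounded derivatives near $(0,t)$. Replace them by their $l$-jets at $(0,t)$; the error is $O(\theta^{lm_1})$. Then replace the resulting section of $\cJ_l^*$ by its Taylor polynomial of degree $l$ in $t$; the error is $O(\nu^{lm_2})$.

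By Lemma~\ref{normal}(a) we obtain $r_m\in\cS_D$ such that
$$S_{T^mw}(y)\bX=\langle r_m(y),j^l\bX\rangle+O(\rho^m)$$
for each of the finitely many pairs in \eqref{moments}. Hence $S_w(0)(\bX_0\circ T^m)=O(\rho^m)$. By \eqref{taylor}, $S_w(0)\Pi_\rho\bX_0=0$. As $w$ is arbitrary, $\Pi_\rho\bX_0\in\mathcal X$.
\end{proof}

Let $\cW_k$ be the envelope in the bundle of $k$-jets along $V$. By Lemmas~\ref{env}(a), \ref{realize} and~\ref{finite}, its rank is at most $r$ for all $k$. So for some $k$ the surjection $\cW_{k+1}\to\cW_k$ is an isomorphism. Fix this $k$ and put $\cW=\cW_k$.

The $(k+1)$-jet along $V$ of the first component of a matching pair is now a linear function of its $k$-jet. This function is continuous on $\T^d$ and uniformly smooth along stable lines. So the $k$-jet satisfies a linear differential equation along paths in $V$.

Solve this equation along a short path from $z$ to $z+v$, and along the images of the path under the stable flow. The solution operator is uniformly smooth in the stable parameter and maps data to data. By Lemma~\ref{env}(b) it preserves $\cW$, and its restriction to $\cW$ is determined by its action on data. We obtain maps
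$$\tau(z+v,z)\colon\cW(z)\to\cW(z+v),\qquad v\in V,$$
which compose correctly and commute with $A$. Pulling back by $O(\log(2+|v|))$ iterates gives
\begin{equation}\label{polygrowth}
\|\tau(z+v,z)\|\le C(1+|v|)^{C_1}.
\end{equation}

\subsection{Bernstein's inequality}
For $v\in V$ and $y\in\R$, let $\chi_v(y)\in\cW(0,y)^*$ be $\tau((v,y),(0,y))$ followed by taking the value of a jet.

\begin{lemma}\label{bern}
The sections $\chi_v$, $v\in V$, span a finite dimensional space.
\end{lemma}

\begin{proof}
By invariance,
\begin{equation}\label{renorm}
\chi_v(y)=\chi_{L^mv}(\nu^my)\circ A^m .
\end{equation}
Divide the segment from $0$ to $L^mv$ into $N\asymp\lambda^m$ short steps. Extend each step of $\tau$ to the whole jet bundle, by composing with the orthogonal projection to $\cW$. Then $\chi_{L^mv}(t)$ is a product of $N+1$ matrices which are uniformly smooth on $|t|\le2$. By \eqref{polygrowth}, every product of consecutive factors is $O(N^{C_1})$.

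Fix $\eps>0$ with $\lambda^{1+\eps}\nu<1$. By Jackson's theorem, each factor can be approximated on $[-2,2]$ by a polynomial of degree $N^\eps$, with error smaller than any power of $N^{-1}$. Because of the bound on consecutive products, the product of these polynomials approximates $\chi_{L^mv}$ with error again smaller than any power of $N^{-1}$.

This product has degree $O(N^{1+\eps})$ and size $O(N^{C_1})$. By Bernstein's inequality, its $D$-th derivative on $[-1,1]$ is $O(N^{C_1+(1+\eps)D})$. Insert its Taylor polynomial of degree $D-1$ into \eqref{renorm}. On any compact $y$-interval, $\chi_v$ is then within
$$O\big(C_0^m\lambda^{C_1m}(\lambda^{1+\eps}\nu)^{Dm}\big)+o(1)$$
of the restriction to $\cW$ of a section in $\cS_{D+D_0}$. For a large $D$, independent of $v$, this tends to zero as $m\to\infty$. So $\chi_v$ lies in the finite dimensional space of such restrictions.
\end{proof}

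We can now finish the proof of Proposition~\ref{main}. Let $(X,X')$ be any matching pair and let $(n_u,n_s)\in\Z^d$. For $v\in V$, the number $X(n_u+v)$ is the value of $\chi_v(-n_s)$ on the jet of $X$ at $n_u$, which does not depend on $v$. By Lemma~\ref{bern}, the functions $v\mapsto X(x+v)$ with $x\in\Gamma$ lie in a fixed finite dimensional space. By continuity the same holds for all $x\in U$.

The span of all these functions is invariant under $T$ and under translations of $V$. So it consists of polynomials in the linear coordinates of $V$. If $X\in\cP$, Lemma~\ref{good} shows that $X$ is good. Hence $X$ is constant along $V$. This proves Proposition~\ref{main}, and with it Theorem~\ref{A}.\qed

\begin{thebibliography}{GLRH}
\bibitem[B]{B} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, 1975.
\bibitem[CL]{CL} M. Ceki\'c, T. Lefeuvre, \emph{The holonomy inverse problem}, J. Eur. Math. Soc.
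\bibitem[DG]{DG} J. DeWitt, A. Gogolev, \emph{Dominated splitting from constant periodic data and global rigidity of Anosov automorphisms}, Geom. Funct. Anal. 34 (2024).
\bibitem[F]{F} J. Franks, \emph{Anosov diffeomorphisms}, Proc. Sympos. Pure Math. 14 (1970).
\bibitem[G1]{G1} A. Gogolev, \emph{Smooth conjugacy of Anosov diffeomorphisms on higher dimensional tori}, J. Mod. Dyn. 2 (2008).
\bibitem[G2]{G2} A. Gogolev, \emph{Bootstrap for local rigidity of Anosov automorphisms on the 3-torus}, Comm. Math. Phys. 352 (2017).
\bibitem[G3]{G3} A. Gogolev, \emph{How typical are pathological foliations in partially hyperbolic dynamics: an example}, Israel J. Math. 187 (2012).
\bibitem[GG]{GG} A. Gogolev, M. Guysinsky, \emph{$C^1$-differentiable conjugacy of Anosov diffeomorphisms on three dimensional torus}, Discrete Contin. Dyn. Syst. 22 (2008).
\bibitem[GKS]{GKS} A. Gogolev, B. Kalinin, V. Sadovskaya, \emph{Local rigidity for Anosov automorphisms}, Math. Res. Lett. 18 (2011).
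\bibitem[GLRH]{GLRH} A. Gogolev, M. Leguil, F. Rodriguez Hertz, \emph{Smooth rigidity for 3-dimensional dissipative Anosov flows}, arXiv:2510.23872.
\bibitem[GRH]{GRH} A. Gogolev, F. Rodriguez Hertz, \emph{Smooth rigidity for very non-algebraic Anosov diffeomorphisms of codimension one}, arXiv:2105.10539.
\bibitem[GRH2]{GRH2} A. Gogolev, F. Rodriguez Hertz, \emph{Smooth rigidity for codimension one Anosov flows}, arXiv:2112.01595.
\bibitem[GK]{GK} M. Guysinsky, A. Katok, \emph{Normal forms and invariant geometric structures for dynamical systems with invariant contracting foliations}, Math. Res. Lett. 5 (1998).
\bibitem[HPS]{HPS} M. Hirsch, C. Pugh, M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, 1977.
\bibitem[J]{J} J.-L. Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana 4 (1988).
\bibitem[KS]{KS} B. Kalinin, V. Sadovskaya, \emph{Periodic data rigidity for cocycles and hyperbolic automorphisms}, arXiv:2604.13401.
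\bibitem[KK]{KK} A. Katok, A. Kononenko, \emph{Cocycles' stability for partially hyperbolic systems}, Math. Res. Lett. 3 (1996).
\bibitem[Kr]{Kr} A. Krener, \emph{A generalization of Chow's theorem and the bang-bang theorem to nonlinear control problems}, SIAM J. Control 12 (1974).
\bibitem[dlL]{dlL} R. de la Llave, \emph{Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems}, Comm. Math. Phys. 150 (1992).
\bibitem[LMM]{LMM} R. de la Llave, J. M. Marco, R. Moriy\'on, \emph{Canonical perturbation theory of Anosov systems and regularity results for the Liv\v sic cohomology equation}, Ann. of Math. 123 (1986).
\bibitem[MM]{MM} J. M. Marco, R. Moriy\'on, \emph{Invariants for smooth conjugacy of hyperbolic dynamical systems I}, Comm. Math. Phys. 109 (1987).
\bibitem[MP]{MP} J. Marshall Reber, S. Pavez-Molina, \emph{Local smooth rigidity of Anosov diffeomorphisms in $\T^3$}, arXiv:2603.29155.
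\bibitem[N]{N} S. Newhouse, \emph{On codimension one Anosov diffeomorphisms}, Amer. J. Math. 92 (1970).
\bibitem[P]{P} W. Parry, \emph{The Liv\v sic periodic point theorem for non-abelian cocycles}, Ergodic Theory Dynam. Systems 19 (1999).
\bibitem[PP]{PP} W. Parry, M. Pollicott, \emph{Zeta functions and the periodic orbit structure of hyperbolic dynamics}, Ast\'erisque 187--188 (1990).
\bibitem[S]{S} S. Sternberg, \emph{Local contractions and a theorem of Poincar\'e}, Amer. J. Math. 79 (1957).
\bibitem[W]{W} Z. J. Wang, \emph{Global periodic-data rigidity for irreducible toral automorphisms}, arXiv:2606.29603.
\end{thebibliography}
\end{document}
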